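\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\sm}{\setminus}
\newcommand{\sse}{\subseteq}
\newcommand{\Gm}{\Gamma}
\DeclareMathOperator{\vol}{vol}

\title{An Approximate Cut Condition for Edge-Disjoint Paths,\\ and Integral Concurrent Flow with Congestion Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study when \emph{all} demands of an undirected multiflow instance can be routed
integrally. An instance has \emph{slack} $L$ if every cut contains at least $L$ times as many
edges as it separates demands.

We prove that slack $(\log n)^{O(1)}$ guarantees edge-disjoint paths for all demands in every
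$n$-vertex graph that has no cut of size exactly three. This covers Eulerian graphs and
$4$-edge-connected graphs, with arbitrary demands. In a general graph, the same slack therefore
guarantees a half-integral multiflow. The paths can be found in randomized polynomial time, which
gives a polylogarithmic approximation for Integral Concurrent Flow with congestion $2$.
Chalermsook, Chuzhoy, Ene and Li (2012) had obtained such an approximation with constant
congestion. The value $2$ is best possible: in general graphs, even polynomial slack does not
guarantee edge-disjoint paths.

The proof has two parts. The first finds, inside the given graph, an edge-disjoint model of a
highly connected graph that approximately retains the cuts between highly connected terminals.
The second routes demands through such a model while rerouting a few previously chosen paths at
their points of contact with it.
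\end{abstract}

\section{Introduction}

A recurring question in the theory of multiflows is whether narrow cuts are the only obstacle to
routing. The \emph{cut condition} asks that no cut separate more demands than it has edges. For
one commodity it guarantees edge-disjoint paths, by Menger's theorem. Together with a parity
hypothesis it also does so for two commodities~\cite{RW}, and for several classes of planar
instances~\cite{OS,Sey}. In general it does not even guarantee a fractional solution. It does,
however, come close: for $k$ demands, a fractional multiflow exists whenever the cut condition
holds with a factor $O(\log k)$ to spare~\cite{AR,LLR}.

It is natural to ask for an integral counterpart of this last theorem, valid for all supply and
demand graphs. Some concession is needed, since two edge-disjoint paths cannot cross in a planar
graph of maximum degree three~\cite{GVY}. Randomized rounding~\cite{RT} routes all demands if each
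edge may be used $O(\log n/\log\log n)$ times. Chalermsook, Chuzhoy, Ene and Li~\cite{CCEL} showed
that with polylogarithmic slack a constant number of uses suffices. Their motivation was the
\emph{Integral Concurrent Flow} problem (basic-ICF): given capacities and demands $D(u,v)$,
maximize $\lambda$ so that every pair $u,v$ is simultaneously joined by
$\lfloor\lambda D(u,v)\rfloor$ paths. To our knowledge, it has remained open whether the
congestion can be brought down to $2$, and whether a parity hypothesis, as in the classical
theorems, removes it altogether.

\paragraph{Our results.}
We answer both questions affirmatively. Call a graph \emph{$3$-cut-free} if none of its cuts has
exactly three edges. Eulerian graphs and $4$-edge-connected graphs are $3$-cut-free, and so is
any graph once its edges are doubled. Our main result (Theorem~\ref{main}) is that in a
$3$-cut-free graph, polylogarithmic slack guarantees edge-disjoint paths for \emph{every} demand.
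No assumption is made on the demand graph, and the paths are found in randomized polynomial time.
It follows that Integral Concurrent Flow has a $(\log n)^{O(1)}$-approximation with congestion $2$
in all graphs, and with no congestion in $3$-cut-free graphs (Corollary~\ref{icf}).

These statements are tight apart from the exponent of the logarithm, which is large and which we
have not tried to optimize. Slack $\Omega(\log n)$ is necessary even for fractional routing, and
without the hypothesis on cuts, slack $\Omega(n^{1/6})$ does not guarantee edge-disjoint paths
(Appendix~\ref{tight}).

\paragraph{Our techniques.}
If the whole graph has polylogarithmic edge-connectivity, the result follows quickly from a theorem
of Rao and Zhou~\cite{RZ}. As in the work of Andrews~\cite{And} and Chalermsook et al.~\cite{CCEL},
we aim to reduce to this case by contracting clusters. The difficulty is to do so without using
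any edge twice.

We first treat a set of terminals that are highly connected to one another. We construct a highly
connected graph $F$ whose edges are represented by edge-disjoint connected subgraphs of the input,
with adjacent edges represented by intersecting subgraphs (Theorem~\ref{model}). Paths in $F$ then
lift with no congestion. Since the vertices of $F$ need only have polylogarithmic degree, we can
afford polynomial losses when building them, and this lets us use the grid and flat wall theorems.
The absence of $3$-cuts is used at a single point, to exclude a flat wall.

In general the terminals form many such sets, and the paths of one set may have to pass through the
region needed by another. We order the sets so that each region is entered by only $O(\log^2 n)$
earlier paths. We then show that these paths can be diverted into $F$ at the cost of a few of its
edges (Theorem~\ref{route}).

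\paragraph{Related work.}
Most work on integral routing maximizes the \emph{number} of routed demands. For that objective,
Chuzhoy~\cite{Chu} obtained a polylogarithmic approximation with congestion $14$, and Chuzhoy and
Li~\cite{CL} with congestion $2$. With no congestion, polylogarithmic approximations were obtained
for graphs with minimum cut $\Omega(\log^5n)$~\cite{RZ}, and for planar graphs that are Eulerian or
$4$-edge-connected~\cite{Kle,KK13}. Such algorithms may leave most demands unrouted, and repeating
them until all demands are served multiplies the congestion by the number of rounds. Chekuri,
Shepherd and Weibel~\cite{CSW} study the different question in which capacities are scaled up until
an integral multiflow exists.

We borrow several ideas. The clustering that minimizes the number of edges between clusters comes
from~\cite{Chu}, and Lemma~\ref{prs} adapts an argument of Plotkin, Rao and Smith~\cite{PRS}. That
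$4$-edge-connectivity lets edge-disjoint paths cross in a large wall was shown
in~\cite{KK15,CDKS,Liu}; we need a version with polynomial bounds that holds inside a cluster.
Lemma~\ref{link} is an edge version of the clique-linkage lemma of Robertson and
Seymour~\cite{RS}. Rerouting one family of paths at its contacts with another goes back to
Pym~\cite{Pym}, and was used by Ibrahimpur and Swamy~\cite{IS} to pack odd trails; we phrase it
using stable matchings. The clique gadget of Section~\ref{sec:router} also appears in~\cite{IS}.

\section{Preliminaries and notation}

Graphs are undirected and may have parallel edges; loops are discarded. We write $\delta(X)$ for
the set of edges leaving a vertex set $X$, and $d(X)=|\delta(X)|$. The number of edges between
disjoint sets $X,Y$ is $e(X,Y)$. A \emph{demand graph} for $G$ is a graph $H$ on vertices of $G$.
To \emph{route} $H$ is to find edge-disjoint paths in $G$, one joining the ends of each edge of $H$.
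We say that $H$ has \emph{slack $L$} in $G$ if $d_G(X)\ge L\,d_H(X)$ for all $X$. Note that
identifying vertices of a $3$-cut-free graph leaves it $3$-cut-free.

Throughout, the input graph has $m$ edges and no isolated vertices, and
\[
\ell=\ell_0+\lceil\log_2 2m\rceil,\qquad \alpha=\ell^{-2}.
\]
Here $\ell_0$ is a large absolute constant, so a factor $\ell$ absorbs any constant. All auxiliary
graphs have size $m^{O(1)}$. ``With high probability'' means with probability $1-2^{-c\ell}$ for as
large a constant $c$ as we wish. ``Efficiently'' means in randomized polynomial time, with high
probability.

\begin{definition}
\begin{enumerate}
\item[(a)] A \emph{touching family} is a list of pairwise edge-disjoint connected subgraphs, every
two of which share a vertex. A one-vertex subgraph may be repeated.
\item[(b)] A \emph{model} of a graph $F$ in $G$, \emph{rooted} at $C\sse V(F)\cap V(G)$, assigns
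pairwise edge-disjoint connected subgraphs $B_e$ of $G$ to the edges $e$ of $F$, so that $B_e$ and
$B_f$ share a vertex whenever $e$ and $f$ do, and $B_e$ contains every end of $e$ that lies in $C$.
\item[(c)] The \emph{ports} of a vertex set $S$ are the ends in $S$ of the edges of $\delta(S)$,
counted with multiplicity. We call $S$ \emph{well-linked} if it induces a connected subgraph and,
for every $X\sse S$, the number $e(X,S\sm X)$ is at least $\alpha$ times the smaller of the numbers
of ports of $S$ in $X$ and in $S\sm X$.
\end{enumerate}
\end{definition}

Disjoint connected vertex sets that are pairwise adjacent yield a touching family: for each pair,
add a joining edge to one of the two sets. We use the following known results.

\begin{fact}[Karger~\cite{Kar}]\label{karger}
If edges are kept independently, and every cut has expected size at least $\ell^2$, then with high
probability all cuts are within a factor $2$ of their expectations. An $N$-vertex graph with
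minimum cut $\lambda>0$ has at most $N^{2j}$ cuts of size at most $j\lambda$, for each integer
$j\geq1$.
\end{fact}

\begin{fact}[Rao and Zhou~\cite{RZ}]\label{rz}
There is a constant $c_1\ge1$ such that, given an $\ell^{c_1}$-edge-connected graph and $k$ unit
demands that are fractionally routable in it, we can efficiently route at least $k/\ell^{c_1}$ of them.
\end{fact}

Parallel edges and repeated terminals cause no difficulty here: replace each vertex by a clique
with one node for each incident edge or demand.

\begin{fact}[Chuzhoy~\cite{Spars}]\label{wl}
Any vertex set $P$ can be efficiently partitioned into well-linked sets $S$ with $d(S)\le d(P)$ and
$\sum_S d(S)\le 1.2\,d(P)$.
\end{fact}

\begin{fact}[Chekuri, Khanna and Shepherd~\cite{CKS}]\label{group}
If a connected set $S$ has at least $p$ ports, we can efficiently partition them into groups of
size between $p$ and $3p$, and find edge-disjoint trees inside $S$, one containing each group.
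\end{fact}

\begin{fact}[Chen et al.~\cite{Conf}]\label{conf}
Suppose that supplies at the nodes of a digraph can be sent fractionally to $k$ sinks, with at most
$\eta$ units passing through or ending at any node. Then we can efficiently partition the non-sink
nodes with positive supply among disjoint trees rooted at the sinks, each of total supply at most
$(1+\ln k)\eta$.
\end{fact}

A \emph{$g$-wall} is a subdivided hexagonal grid with $g$ disjoint horizontal paths and $g$
disjoint vertical paths, as defined in~\cite{KTW}. Its \emph{branches} are the paths into which its
degree-$3$ vertices divide it. Its \emph{pegs} are distinguished degree-$2$ vertices of the outer
cycle, and every face along the top row contains one.

\begin{fact}[Chekuri and Chuzhoy~\cite{CC}]\label{grid}
There is a constant $c$ such that we can efficiently find a $g$-wall in any graph of treewidth at
least $(2g)^c$.
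\end{fact}

\begin{fact}[Kawarabayashi, Thomas and Wollan~\cite{KTW}]\label{flat}
Given a $49152s^{24}(60s^2+g)$-wall $W$ in a graph $J$, we can efficiently find one of the following:
\begin{enumerate}
\item[(i)] a $K_s$-minor of $J$, each of whose branch sets meets at least $s$ horizontal paths of $W$;
\item[(ii)] a set $A$ of at most $12288s^{24}$ vertices and a $g$-subwall $W'$ that is flat in $J-A$.
\end{enumerate}
\end{fact}

We use only this consequence of flatness. There is a separation $(U_1,U_2)$ of $J-A$ with
$V(W')\sse U_2$, such that $\Omega=U_1\cap U_2$ lies on the outer cycle of $W'$ and contains its
pegs, and $J[U_2]$ does not contain two disjoint paths whose four ends lie in $\Omega$ and
alternate on that cycle.

\section{Main results and proof overview}

\begin{theorem}\label{main}
There is a constant $c_0$ with the following property. If $G$ is $3$-cut-free and $H$ has slack
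$\ell^{c_0}$ in $G$, then $H$ can be routed in $G$, and the routing can be found efficiently.
\end{theorem}

Section~\ref{sec:ext} allows capacities and replaces $\log m$ by $\log n$. We derive
Theorem~\ref{main} from two results. Call a graph \emph{$\Lambda$-solid} if each of its components
is a single vertex or is $\Lambda$-edge-connected.

\begin{theorem}\label{model}
For every integer $\Lambda\ge\ell^2$ there are integers $\theta,\beta\le\Lambda^{O(1)}$ such that the
following holds. Let $\Gm$ be a $3$-cut-free graph with at most $m$ edges, let $C$ be a set of at
least two vertices that are pairwise $\theta$-edge-connected in $\Gm$, and let $r\notin C$ be a
vertex. We can efficiently find a $\Lambda$-solid graph $F$ and a model of $F$ in $\Gm-r$ rooted at
$C$, such that for every $X\sse V(F)$ there is $Y\sse V(\Gm)$ with
\[
Y\cap C=X\cap C\qquad\text{and}\qquad d_\Gm(Y)\le\beta\bigl(d_F(X)+d_\Gm(r)\bigr).
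\]
\end{theorem}

\begin{theorem}\label{route}
There is a constant $c_2$ such that the following holds whenever $M\ge1$ and
$\Lambda\ge M^2\ell^{c_2}$. Suppose we are given a model in $G$, rooted at $C$, of a
$\Lambda$-solid graph $F$; a demand graph $H$ on $C$ with slack $\Lambda$ in $F$; and edge-disjoint
paths $\mathcal P$ in $G$, at most $M$ of which use an edge of the model. We can efficiently find
\begin{enumerate}
\item paths for the demands of $H$ that lie inside the model, and
\item for each $P\in\mathcal P$, a path with the same ends that lies in the union of $P$ and the
model, and equals $P$ if $P$ uses no edge of the model,
\end{enumerate}
so that all these paths are edge-disjoint.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M=\ell^2$ and $\Lambda=M^2\ell^{c_2}$, and take $\theta,\beta$ from Theorem~\ref{model}. We show
that slack $L=2\beta\theta\ell\Lambda$ suffices.

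Compute a Gomory--Hu tree of $G$ and contract its edges of weight at least $\theta$. Call the nodes
of the resulting tree \emph{classes}. The vertices of a class are pairwise
$\theta$-edge-connected. Since $L\ge\theta$, both ends of each demand lie in the same class.

Now take a centroid decomposition of the tree of classes. The whole tree is the \emph{region} of
depth $0$. Each region has a \emph{center}, a class whose removal leaves subtrees of at most half
the size, and these subtrees are its child regions. All depths are at most $\ell$. At most $j$ tree
edges leave a region of depth $j$, and each represents a cut of size less than $\theta$. Viewing a
region as a set $A$ of vertices of $G$, we thus have $d_G(A)\le\theta\ell$.

We process parents before children, and route the demands inside the center of each region when it
is processed. Call a region \emph{pending} if it is unprocessed but all its ancestors are processed.
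Pending regions are disjoint. We maintain the following invariant.
\begin{center}
\emph{At most $j\ell$ of the current paths meet any pending region of depth $j$.}
\end{center}

Consider a pending region $A$ of depth $j$, with center $C$ and demands $H_C$ inside $C$. If there
are no such demands, there is nothing to do. Otherwise, let $\Gm$ be obtained from $G$ by identifying
$V(G)\sm A$ to a vertex $r$ (an isolated vertex if $A=V(G)$). Theorem~\ref{model} gives a graph $F$
and a model in $\Gm-r=G[A]$. If $X\sse V(F)$ has $x=d_{H_C}(X)\ge1$, the corresponding set $Y$ satisfies
\[
Lx\le d_\Gm(Y)\le\beta\bigl(d_F(X)+\theta\ell\bigr),
\]
and so $d_F(X)\ge\Lambda\theta\ell x$. Hence the demand graph consisting of $\theta\ell$ copies of
$H_C$ has slack $\Lambda$ in $F$. By the invariant, at most $M$ current paths use edges of the model.
Apply Theorem~\ref{route}. For each demand of $H_C$, keep one of its $\theta\ell$ paths,
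independently and uniformly at random, and discard the others.

It remains to verify the invariant. The new paths lie in $A$, and a rerouted path acquires no new
vertex outside $A$. So the other pending regions are unaffected. Let $A'$ be a child of $A$. Any old
path that now meets $A'$ met $A$ before, so there are at most $j\ell$ of them. A new path that meets
$A'$ starts outside $A'$, and so uses an edge of $\delta(A')$. Thus at most $\theta\ell$ new paths met
$A'$ before the sampling, and the expected number kept is at most $1$. By the Chernoff bound, with
high probability at most $\ell$ are kept, for every child $A'$.
\end{proof}

We prove Theorem~\ref{route} in Section~\ref{sec:route}. Each end of an old path is followed until
it has met sufficiently many subgraphs of the model. A stable matching then selects a contact at which
it leaves its old course and joins the model.

We prove Theorem~\ref{model} in Section~\ref{sec:model}. The graph is divided into well-linked
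clusters, and the boundary of each cluster is divided into cells that can be made to touch. The
graph of cells has good expansion on small sets, so it can be partitioned into clique minors whose
branch sets are not too large. These clique minors are the vertices of $F$, and a random matching of
their branch sets supplies the edges. The fact that cells can be made to touch is proved last, in
Section~\ref{sec:router}.

\section{Proof of Theorem~\ref{route}: routing through a model in the presence of other paths}
\label{sec:route}

We begin with highly connected graphs. The layering argument is the one used in~\cite{CCEL}.

\begin{lemma}\label{layers}
There is a constant $c_3$ such that, if $F$ is $\ell^{c_3}$-edge-connected and $H$ has slack
$\ell^{c_3}$ in $F$, then we can efficiently route $H$ in $F$.
\end{lemma}

\begin{proof}
Let $c_3=2c_1+5$. Assign each edge of $F$ to one of $N=\ell^{c_1+2}$ layers uniformly at random. By
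Fact~\ref{karger}, every layer contains at least a $1/(2N)$ fraction of every cut. So each layer is
$\ell^{c_1}$-edge-connected, and $H$ has slack $\ell^2$ in it. By~\cite{AR,LLR}, $H$ is fractionally
routable in each layer. Apply Fact~\ref{rz} to the layers in turn, each time with the demands that
remain. At the end at most $|E(H)|(1-\ell^{-c_1})^N<1$ demands remain.
\end{proof}

We now prove Theorem~\ref{route}, with $c_2=c_3+1$. The components of $F$ can be handled one at a
time, because work on one component adds no edges from the model of another to any path. So assume
that $F$ is $\Lambda$-edge-connected. We may also assume that each $B_e$ is a tree. Say that a path
\emph{hits} $e\in E(F)$ if it uses an edge of $B_e$. Paths of $\mathcal P$ that hit nothing are left alone.

\paragraph{Step 1: paths with few contacts.}
Initially no edge of $F$ is marked. As long as some remaining path of $\mathcal P$ hits fewer than
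$6M$ unmarked edges, we \emph{settle} it: it will stay unchanged, and we mark the edges that it hits.

Each unsettled path now hits at least $6M$ unmarked edges. From each of its two ends, take the
shortest subpath that hits $3M$ unmarked edges, and call it a \emph{stub}. The two stubs of a path are
edge-disjoint, since otherwise the path would hit at most $6M-1$ unmarked edges. Let $E_1$ be the set
of unmarked edges hit by stubs. At most $6M^2$ edges are marked or lie in $E_1$.

Since $F$ has minimum degree at least $\Lambda$, we can greedily choose distinct edges $f(e)$, for
$e\in E_1$, such that $f(e)$ is adjacent to $e$, unmarked, and not in $E_1$. Root the tree $B_e$ at a
vertex that it shares with $B_{f(e)}$.

\paragraph{Step 2: choosing the contacts.}
Form a bipartite multigraph between the stubs and $E_1$. It has one edge, called a \emph{contact},
between $\sigma$ and $e$ for each edge of $G$ common to $\sigma$ and $B_e$. A stub prefers contacts
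that occur earlier on it, starting from the end of its path. An element $e\in E_1$ prefers contacts
nearer to the root of $B_e$, with ties broken arbitrarily. Take a stable matching~\cite{GS}. Every stub
is matched: otherwise all of its $3M$ neighbors would be matched, but there are at most $2M$ stubs.

Suppose $\sigma$ is matched to $e$ through the contact $x$. Let $R_\sigma$ be the union of
\begin{itemize}
\item the initial part of $\sigma$, up to and including $x$;
\item the path in $B_e$ from the end of $x$ nearer the root to the root; and
\item the tree $B_{f(e)}$.
\end{itemize}
This is a connected subgraph containing the start of $\sigma$.

We claim that the subgraphs $R_\sigma$ are edge-disjoint from one another and from the settled paths.
Settled paths hit only marked edges, and stubs do not hit any $f(e)$. So the only possible overlap is
an edge $y$ that lies on the path from $x$ to the root of $B_e$ and also in the retained part of some
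stub $\sigma'$, possibly $\sigma$ itself. Then $e$ prefers $y$ to $x$. The contact $y$ is not in the
matching, so it strictly precedes the matched contact of $\sigma'$, and $\sigma'$ prefers it too. This
contradicts stability.

\paragraph{Step 3: routing.}
Let $F'$ be obtained from $F$ by deleting the marked edges, $E_1$ and $f(E_1)$. At most $12M^2$ edges
are deleted, so $d_{F'}(X)\ge d_F(X)/2$ for all $X$. For each unsettled path, with stubs matched to $e$
and $e'$, add to $H$ a demand between an end of $f(e)$ and an end of $f(e')$. (If these ends coincide,
then $B_{f(e)}$ meets $B_{f(e')}$ and no demand is needed.) For a nonempty proper subset $X$ of $V(F)$,
the enlarged demand graph has at most
\[
d_H(X)+M\le \frac{2M}{\Lambda}\,d_F(X)\le\frac{4M}{\Lambda}\,d_{F'}(X)
\]
demands across $X$. Hence Lemma~\ref{layers} routes it in $F'$.

Replace each resulting path by the union of the trees $B_e$ over its edges. These unions are connected
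and edge-disjoint, and they share no edge with any $R_\sigma$ or any settled path. For a demand of $H$,
the union contains both ends, as the model is rooted at $C$. For an added demand, the union meets the
two corresponding subgraphs $R_\sigma$ and $R_{\sigma'}$, and together they contain a replacement for
the old path. Outside the model, this replacement uses only the stubs of that same path. \qed

\section{Proof of Theorem~\ref{model}: constructing a highly connected model}\label{sec:model}

We need two ways of decomposing a graph. For the first, fix a graph, a number $K$ and a set of
\emph{protected} vertices. A \emph{$K$-partition} is a partition of the vertex set in which every part
is either a singleton, or a well-linked set $S$ with $d(S)\le K$ that contains no protected vertex. For
a union $P$ of parts, let $\vol(P)=\sum_{S\sse P}d(S)$, the sum being over parts. A $K$-partition is
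\emph{stable} if it minimizes the volume of the whole vertex set.

\begin{lemma}\label{stable}
In a stable $K$-partition, let $P$ be a union of parts that has no protected vertex and satisfies
$\vol(P)>2d(P)$. Then the partition of $P$ given by Fact~\ref{wl} contains a well-linked set $Y$ with
$d(Y)>K$. In particular, $d(P)>K$.
\end{lemma}

\begin{proof}
Otherwise, substituting that partition for the parts inside $P$ gives a $K$-partition of smaller volume.
\end{proof}

We do not need to compute a stable partition. We use stability only through Lemma~\ref{stable}, and
only for sets $P$ that the construction explicitly finds. An algorithm can therefore start with the
partition into singletons. Whenever the conclusion of the lemma fails for such a set, it improves the
partition as in the proof and restarts the construction that depends on it. The volume is an integer
between $0$ and $2m$, so there are at most $2m$ restarts. We leave this implicit from now on.

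For the second decomposition, let $\Psi$ be a graph with positive edge weights $\omega$ and node masses
$\mu$. We write $\omega(X)$ for the total weight of the edges leaving $X$.

\begin{lemma}\label{prs}
Suppose that $1\le\mu(a)\le\Delta$ and $\omega(\{a\})\le2\mu(a)$ for every node $a$, and that the total
mass is at most $2m$. Let $t,\rho\ge2$ be integers, and put $\Delta'=t\rho\ell^4\Delta$. For any
$X\sse V(\Psi)$, we can efficiently find one of the following:
\begin{enumerate}
\item[(a)] $t$ disjoint, connected, pairwise adjacent subsets of $X$, each of mass between $\Delta'$
and $2\Delta'$;
\item[(b)] a partition of $X$ into connected pieces of mass at most $t^2\rho^2\ell^6\Delta$, such that
the edges between pieces have total weight at most $\mu(X)/\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U\sse X$ have mass greater than $t^2\rho^2\ell^6\Delta=t\rho\ell^2\Delta'$. We find either (a), or a
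set $R\sse U$ with $\mu(U)/4\le\mu(R)\le\mu(U)/2$ that is joined to $U\sm R$ by weight at most
$5\mu(U)/(\rho\ell^2)$. Recursing on both sides has depth $O(\ell)$, so if (a) never occurs, splitting the
final sets into components gives (b).

Start with $R=U$. We keep a list, initially empty, of disjoint, connected, pairwise adjacent subsets of
$U\sm R$ with masses in $[\Delta',2\Delta']$. While $\mu(R)>\mu(U)/2$, perform the first step below that
applies. Distances count edges.
\begin{enumerate}
\item If a listed set has no neighbor in $R$, remove it from the list.
\item If some ball $Q$ of $\Psi[R]$ has $\mu(Q)\le\mu(R)/2$ and is joined to $R\sm Q$ by weight at most
$\mu(Q)/(\rho\ell^2)$, delete $Q$ from $R$.
\item Otherwise, every ball of mass at most $\mu(R)/2$ grows in mass by a factor $1+1/(2\rho\ell^2)$ when
its radius increases by one. Hence $\Psi[R]$ is connected and has diameter $O(\rho\ell^3)$. Using fewer
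than $t$ shortest paths from one node, find a connected subset of $R$ that is adjacent to every listed
set. Its mass is $O(t\rho\ell^3\Delta)\le\Delta'$. Enlarge it, one adjacent node at a time, until its mass
reaches $\Delta'$. Move it from $R$ to the list.
\end{enumerate}
If the list ever has $t$ members, we have (a). Otherwise, the process ends with
$\mu(U)/4\le\mu(R)\le\mu(U)/2$. Each edge from $R$ to $U\sm R$ goes to a deleted ball or to a set still on
the list. So these edges have weight at most $\mu(U)/(\rho\ell^2)+4t\Delta'\le5\mu(U)/(\rho\ell^2)$.
\end{proof}

The next lemma is where we use that the graph is $3$-cut-free.

\begin{lemma}\label{router}
There is a constant $c_4\ge4$ such that the following holds. Let $z\ge\ell$ be an integer, and let $S$
be a well-linked set in a $3$-cut-free graph $\Gm$, with $d(S)\ge z^{c_4}$. Let $T_1,\dots,T_q$ be
edge-disjoint trees in $\Gm[S]$, each containing more than $z/\alpha$ ports of $S$. Let $Z_i\sse V(T_i)$
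be nonempty sets with $\sum_i|Z_i|\le z$. Then we can efficiently find a touching family
$J_1,\dots,J_q$ in $\Gm[S]$ with $Z_i\sse V(J_i)$ for all $i$.
\end{lemma}

We postpone its proof to Section~\ref{sec:router}, and first deduce Theorem~\ref{model}. Define, in this order,
\begin{gather*}
t=\Lambda\ell^6,\qquad u=48^2t^2\ell^6,\qquad z=6ut,\qquad \Delta=3z^{c_4},\qquad \theta=K=u\Delta,\\
\Delta'=48t\ell^4\Delta,\qquad D=\ell^2\Delta',\qquad \kappa=t\Delta'/6,\qquad \beta=16D\ell^3 .
\end{gather*}
Note that $K\ge t\Delta'$. Protect the vertices of $C\cup\{r\}$, and take a stable $K$-partition of $\Gm$.

\paragraph{Step 1: the graph of cells.}
Divide the ports of each part $S$ into \emph{cells}, as follows. If $S$ is a singleton, each port is a
cell. If $|S|>1$ and $0<d(S)\le\Delta$, all its ports form one cell. If $|S|>1$ and $d(S)>\Delta$, the cells
are the groups given by Fact~\ref{group} with $p=\Delta/3$. In this last case there are at most $3u$ cells,
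and they come with edge-disjoint trees.

Let $\Psi$ be the graph whose nodes are the cells, where the mass $\mu(a)$ is the size of $a$. It has two
kinds of edges. Each edge of $\Gm$ between different parts gives a \emph{real} edge, of weight $1$,
between the cells containing its ends. Any two cells $a,b$ of the same part $S$ are joined by a
\emph{virtual} edge of weight $\mu(a)\mu(b)/d(S)$. Thus $\mu(a)\le\Delta$ and $\omega(\{a\})\le2\mu(a)$.

For a set $X$ of cells, let $\widehat X$ be the union of the parts that have more than half of their ports in
$X$. If $X$ splits the ports of a part and the smaller side has $x$ of them, then $X$ cuts virtual edges of
weight at least $x/2$ within that part. Moving these smaller sides across shows that
\begin{equation}\label{round}
d_\Gm(\widehat X)\le2\omega(X)\qquad\text{and}\qquad \mu(X)\le\vol(\widehat X)+2\omega(X).
\end{equation}
Suppose that $X$ contains no cell of a protected vertex. By Lemma~\ref{stable}, either
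$d_\Gm(\widehat X)>K$ or $\vol(\widehat X)\le2d_\Gm(\widehat X)$. With~\eqref{round}, this gives
\begin{equation}\label{expand}
\omega(X)\ge\min\{\mu(X)/6,\;K/2\}.
\end{equation}

\paragraph{Step 2: hubs.}
A \emph{hub} is a collection of disjoint, connected, pairwise adjacent sets of cells, called its
\emph{branch sets}. Different hubs will be disjoint. Begin with one hub for each protected vertex $v$,
whose branch sets are the individual cells of $v$. We name this hub $v$.

Let $U$ be the set of cells in no hub. Try to send $\mu(a)$ units of flow from every $a\in U$ to the hubs,
using edge capacities $12\omega$. If this is impossible, a minimum cut gives $X\sse U$ with
$\omega(X)<\mu(X)/12$. Apply Lemma~\ref{prs} to $X$ with $\rho=48$. In outcome (b), the pieces $P$ have mass
at most $K$, and so~\eqref{expand} yields
\[
\frac{\mu(X)}6\le\sum_P\omega(P)\le\omega(X)+\frac{2\mu(X)}{48}<\frac{\mu(X)}8,
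\]
a contradiction. Hence we get outcome (a). We add it as a new hub, and repeat.

Eventually the flow exists. We may assume that it is acyclic, and that each flow path stops at the first hub
it reaches. At most $25\Delta$ units pass through a cell of $U$, and at most $48\Delta'$ units enter a
branch set. Regard each branch set as a sink and apply Fact~\ref{conf}. This distributes $U$ among the
branch sets so that each stays connected and has mass $O(\ell\Delta')$.

The hubs now partition $V(\Psi)$. Every branch set $N$ has $\omega(N)\le D$. Every hub outside
$C\cup\{r\}$ has $t$ branch sets and mass at least $t\Delta'$.

\paragraph{Step 3: removing $r$ and the small cuts.}
Let $Q$ be the weighted graph obtained from $\Psi$ by contracting each hub. We identify a set of hubs with
the set of their cells. Observe that $\widehat X\cap C=X\cap C$ for every set $X$ of hubs, and that the hub
$r$ has $\omega(r)\le D\,d_\Gm(r)$.

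Start with the single block $V(Q)\sm\{r\}$. As long as the subgraph induced by some block has a cut of
weight less than $\kappa/4$, split the block along it. Suppose we end with $q$ blocks, so that the edges
between blocks have weight at most $(q-1)\kappa/4$.

A block $X$ disjoint from $C$ has $\omega(X)\ge\kappa$ by~\eqref{expand}. A block $X$ containing some but
not all of $C$ has $\omega(X)\ge\theta/2\ge\kappa$ by~\eqref{round}. At most one block contains all of $C$.
Therefore
\[
(q-1)\kappa\le\omega(r)+(q-1)\kappa/2,
\]
and the edges between blocks have weight at most $\omega(r)/2$. Let $Q'$ be obtained from $Q$ by deleting
$r$ and these edges. The deleted weight is at most $1.5D\,d_\Gm(r)$, and every cut of a component of $Q'$ has
weight at least $\kappa/4$.

\paragraph{Step 4: choosing the edges of $F$.}
Each edge of $Q'$ joins two branch sets. We select edges so that no branch set is used twice.

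First keep each edge $e$ of $Q'$ independently with probability $\omega(e)/D$, and call the result $Q''$.
By Fact~\ref{karger}, each cut of weight $y$ in a component of $Q'$ retains at least $y/(2D)$ edges. This
number is at least $\kappa/(8D)=\Lambda\ell^4/48$. By the Chernoff bound, each branch set is incident with
at most $\ell$ edges of $Q''$.

Next, each branch set independently picks at most one of its edges in $Q''$, choosing each with probability
$1/\ell$. Let $F$ be the spanning subgraph of $Q''$ formed by the edges picked at both ends. The edges of
$Q''$ can be partitioned into $2\ell$ matchings of branch sets. So a cut with $x$ edges contains $x/(2\ell)$
edges that survive independently, each with probability $\ell^{-2}$. It therefore keeps at least
$x/(4\ell^3)$ edges, except with probability $\exp(-x/(16\ell^3))$. Since $x\ge\ell^6/48$, the cut-counting
bound in Fact~\ref{karger} shows that with high probability this holds for all cuts of all components.

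Consequently, $d_F(X)\ge\omega_{Q'}(X)/(8D\ell^3)$ for every $X\sse V(F)$. As
$\kappa/(32D\ell^3)=\Lambda\ell/192\ge\Lambda$, the graph $F$ is $\Lambda$-solid. Moreover, $Y=\widehat X$
satisfies $Y\cap C=X\cap C$, and by~\eqref{round},
\[
d_\Gm(Y)\le2\bigl(8D\ell^3d_F(X)+1.5D\,d_\Gm(r)\bigr)\le\beta\bigl(d_F(X)+d_\Gm(r)\bigr).
\]

\paragraph{Step 5: the model.}
For every two branch sets of a hub outside $C\cup\{r\}$, fix one edge of $\Psi$ between them, called a
\emph{link}, and allot it to one of the two. Let $N$ be a branch set used by an edge $e$ of $F$. Choose a
minimal tree $T_N$ in $\Psi[N]$ that contains the end of $e$ in $N$ and the ends in $N$ of all links. If $N$
belongs to a hub $v\in C$, it has no links, and we instead require $T_N$ to contain its cell of $v$. This
tree has at most $t$ leaves. Thus each of its cells is incident with at most $2t$ edges that are tree edges,
links, or $e$.

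For a cell $a$, let $Z_a$ be the set of its ports that belong to real edges among these. If there are none,
let $Z_a$ consist of an arbitrary port of $a$. In each part $S$, we find a touching family $(J_a)$ in
$\Gm[S]$, indexed by the cells of $S$, with $Z_a\sse V(J_a)$. If $S$ is a singleton or has only one cell, take
$J_a=\Gm[S]$. Otherwise Lemma~\ref{router} applies, because $d(S)>z^{c_4}$, each cell has at least
$\Delta/3>z/\alpha$ ports, and $\sum_a|Z_a|\le3u\cdot2t=z$.

For an edge $e$ of $F$ joining the branch sets $N$ and $N'$, let $B_e$ be the union of the subgraphs $J_a$
over the cells $a$ of $T_N$ and $T_{N'}$, together with the real edges among the following: $e$ itself, the
edges of the two trees, and the links allotted to $N$ or $N'$. Cells joined by a virtual edge have intersecting
subgraphs $J_a$, so $B_e$ is connected. The subgraphs $B_e$ are edge-disjoint because no branch set is used
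twice, and they avoid $r$ because the hub $r$ was deleted. If $e$ and $f$ meet at a hub outside $C$, then
$B_e$ and $B_f$ share a vertex by virtue of the link between their branch sets. If $e$ is incident with
$v\in C$, then $v\in V(B_e)$. This is the required model. \qed

\section{Proof of Lemma~\ref{router}: touching families inside a cluster}\label{sec:router}

Let $w=d(S)$ and $s=8z^2/\alpha$. Identify $V(\Gm)\sm S$ to a single protected vertex, and take a stable
$s$-partition $\mathcal S_0$ of the resulting graph. A \emph{mark} is a port of one of the parts inside $S$.
Unless we say otherwise, ``port'' will mean a port of $S$.

Call a touching family with $s$ members in $\Gm[S]$ \emph{anchored} if, whenever at most $z$ edges are deleted
from $\Gm[S]$, every member that lost no edge lies in a component with at least $s/2$ marks.

\begin{claim}\label{marks}
If $X\sse S$ contains at least $s/2$ marks and $e(X,S\sm X)\le z$, then $X$ contains more than half of the ports.
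\end{claim}

\begin{proof}
Otherwise $X$ contains at most $z/\alpha$ ports, since $S$ is well-linked, and so $d(X)\le2z/\alpha$. Let $P$ be
the union of the parts that have more than half of their marks in $X$. Each part is well-linked, so the total
number of marks on the minority side of their part is at most $z/\alpha$. Hence $d(P)\le3z/\alpha\le s$, and
Lemma~\ref{stable} gives $\vol(P)\le6z/\alpha$. Thus $X$ contains at most $7z/\alpha<s/2$ marks, a contradiction.
\end{proof}

\begin{lemma}\label{anchor}
If $c_4$ is large enough, we can efficiently find an anchored family.
\end{lemma}

\begin{lemma}\label{link}
Let $\mathcal B$ be a touching family with at least $z^2+z$ members in some graph, and let $v_1,\dots,v_k$ be
vertices, not necessarily distinct, where $k\le z$. Suppose that for every $B\in\mathcal B$ there are $k$
edge-disjoint paths, one from each $v_i$ to $B$. Then we can efficiently find a touching family $R_1,\dots,R_k$
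with $v_i\in V(R_i)$ for all $i$.
\end{lemma}

We first explain how these two lemmas finish the argument.

\begin{proof}[Proof of Lemma~\ref{router}]
Take an anchored family. Among the sets $X\sse S$ that are disjoint from at least one of its members, choose one
that minimizes
\[
\varphi(X)=e(X,S\sm X)+\textstyle\sum_i|Z_i\sm X|.
\]
This takes one minimum-cut computation per member, and $\varphi(X)\le\varphi(\emptyset)\le z$. Delete the edges
between $X$ and $S\sm X$. By Claim~\ref{marks}, the component containing a member disjoint from $X$ has more than
half of the ports. So $X$ has fewer than half of them, and hence at most $z/\alpha$. In particular, no $T_i$ lies
inside $X$.

Define $\varphi(X)$ \emph{sources} in $S\sm X$: the outer end of each deleted edge, and each element of each
$Z_i\sm X$. At least $s-z\ge z^2+z$ members lost no edge. They all intersect a member disjoint from $X$, so they all
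lie in $S\sm X$. Let $B$ be one of them. If $X'\sse S\sm X$ is disjoint from $B$, then
$\varphi(X\cup X')\ge\varphi(X)$. This says that the number of edges leaving $X'$ in $\Gm[S\sm X]$ is at least the
number of sources in $X'$. By Menger's theorem, the sources have edge-disjoint paths to $B$ in $\Gm[S\sm X]$. So
Lemma~\ref{link} gives a touching family in $\Gm[S\sm X]$ with one member at each source.

Let $J_i$ consist of the part of $T_i$ inside $X$, the deleted edges of $T_i$, and the members at the sources that
arise from these edges or from $Z_i$. As $T_i$ is connected and not contained in $X$, every component of its part
inside $X$ is incident with a deleted edge of $T_i$. As $Z_i\ne\emptyset$, at least one source is assigned to $i$.
It follows that $J_1,\dots,J_q$ is a touching family with $Z_i\sse V(J_i)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{link}]
We perform $k$ rounds, in each of which at most $k$ members become \emph{used}. In round $j$, take edge-disjoint paths
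from $v_1,\dots,v_k$ to some unused member. Stop each path at its first vertex that lies in an unused member, and
select one such member. Let $\mathcal B_j$ be the set of selected members, and declare them used.

Let $J$ be the union of all the stopped paths and all the used members. At least $k$ members remain unused, and they
share no edge with $J$. Build a network from $J$, with unit capacities on its edges. Add a unit arc from a new source
to each $v_i$. For each unused member $B$, add a node with a unit arc to a new sink, and with arcs of infinite capacity
from the vertices common to $B$ and $J$.

Delete fewer than $k$ unit edges or arcs. For some $j$, no member of $\mathcal B_j$ loses an edge. Some path of round
$j$ survives together with its source arc. Some unused member $B$ keeps its sink arc. The surviving path ends in a
member of $\mathcal B_j$, which intersects $B$, so the source still reaches the sink. Hence there is an integral flow of
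value $k$. It gives edge-disjoint paths in $J$ from the $v_i$ to distinct unused members. Let $R_i$ be the $i$th path
together with its member.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{anchor}]
If some vertex $v\in S$ forms a singleton part of degree greater than $s$, then $s$ copies of $v$ form an anchored family.
So assume that $d(S')\le s$ for every part $S'\sse S$. Let $\Gm_0$ be obtained by contracting the parts of $\mathcal S_0$.

Put $g=s^{25}$ and $g'=49152s^{24}(60s^2+g)$. Choose $K_1\ge s$, polynomial in $z$, so that treewidth
$\alpha K_1/(2s)-1$ suffices to find a $g'$-wall by Fact~\ref{grid}. Define
\[
\Phi(\rho)=s^2\rho^2\ell^6K_1\qquad\text{and}\qquad\rho_1=24\,\Phi(8)/\alpha .
\]
Choose the constant $c_4$ so that $z^{c_4}\ge2\Phi(\rho_1)$.

\paragraph{Step 1: many disjoint well-linked sets.}
Take a stable $K_1$-partition of $\Gm_0$, with the outside vertex protected. Contract its parts and delete the outside
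vertex, obtaining $\Psi_1$. Give the edges of $\Psi_1$ unit weight, and give each node mass equal to the number of edges
leaving the corresponding part. These masses are at most $K_1$. Let $\mu_1$ be their sum.

Apply Lemma~\ref{prs} to all of $\Psi_1$ with $t=s$, once with $\rho=\rho_1$ and once with $\rho=8$. Outcome (a) gives $s$
disjoint, connected, pairwise adjacent subsets of $S$, each containing a mark. The resulting touching family is anchored,
since after $z$ deletions at least $s-z$ members remain intact, and they lie in one component. So assume that both
applications give (b).

In the first partition, each piece has mass at most $\Phi(\rho_1)\le w/2$, and so contains at most half of the ports. As $S$
is well-linked, at least $\alpha w/2$ edges join different pieces. Therefore
\[
\mu_1\ge\rho_1\alpha w/2=12\,\Phi(8)\,w .
\]
In the second partition, $\sum_Pd(P)\le w+\mu_1/4\le3\mu_1/8$. The pieces of mass at most $2d(P)$ thus have total mass at most
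$3\mu_1/4$. Hence at least $\mu_1/(4\Phi(8))\ge3w$ pieces have mass greater than $2d(P)$. By Lemma~\ref{stable}, each of them
contains a set $Y$ that is well-linked in $\Gm_0$ and has $d(Y)>K_1$.

View these sets $Y$ as disjoint connected subsets of $S$. Contract each of them in $\Gm[S]$, and take a minimal tree that
contains all the ports. At most $w$ of its nodes contain ports, and fewer than $w$ have degree three or more. So one of the sets
$Y$ contains no port, and either avoids the tree or has degree at most two in it. Fix this set. Then
\begin{equation}\label{two}
\text{all ports lie in the union of at most two components of }\Gm[S]-Y .
\end{equation}

\paragraph{Step 2: a wall in $Y$.}
If $\Gm_0[Y]$ has treewidth $k$, we can delete at most $k+1$ of its nodes so that each remaining component contains at most half
of the ports of $Y$. The deleted nodes are incident with at most $(k+1)s$ edges of $\Gm_0$. Summing the well-linkedness inequality
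over the components gives $(k+1)s\ge\alpha\bigl(d(Y)-(k+1)s\bigr)$, and so $k+1\ge\alpha K_1/(2s)$. We can thus find a $g'$-wall in
$\Gm_0[Y]$. The contracted parts are connected and a wall has maximum degree three, so this wall lifts to a $g'$-wall $W$ in
$\Gm[Y]$. Every horizontal path of $W$ contains at least $s$ marks.

Let $\Gm^*$ be the graph whose nodes are the half-edges of $\Gm[S]$. Two nodes are adjacent if they are halves of the same edge or are
incident with the same vertex. Write $[v]$ for the clique of half-edges at $v$. A subdivision of $W$ appears in $\Gm^*$ as a $g'$-wall
$W^*$: at each vertex of $W$, join one of its half-edges in $W$ to the others. Apply Fact~\ref{flat} to $W^*$ in $\Gm^*$.

Suppose that we get outcome (i). Map each branch set to the subgraph formed by the vertices at its half-edges and the edges with both
halves in it. If two branch sets are adjacent through the two halves of an edge, add that edge to one of the two subgraphs. This gives a
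touching family with $s$ members. Each member meets $s>z$ horizontal paths of $W$, and one of these survives any $z$ deletions. So the
family is anchored.

\paragraph{Step 3: there is no flat subwall.}
Suppose that we get outcome (ii), with apex set $A^*$, subwall $W'^*$ and boundary $\Omega$. Let $W'$ be the corresponding subwall of
$W$. Let $A$ be the set of edges that have a half in $A^*$. No edge of $W'$ lies in $A$. Call a degree-$3$ vertex of $W'$ \emph{deep} if
it is at least ten rows and ten columns away from the outer cycle.

Let $v$ be deep. There cannot be four disjoint paths from $[v]$ to $\Omega$ in $\Gm^*-A^*$. Indeed, stopped on reaching $\Omega$, they
would lie on the wall's side of the separation, and we could join them in pairs through the clique $[v]$ to get two disjoint paths with
alternating ends. By Menger's theorem, at most three half-edges meet all paths from $[v]$ to $\Omega$ in $\Gm^*-A^*$. Let $I_v$ be the set
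of edges to which they belong, and let $X_v$ be the component of $\Gm[S]-A-I_v$ that contains $v$.

After the at most six halves of edges in $I_v$ are deleted from $W'^*$, some horizontal path is intact and is still connected to a peg.
The set $X_v$ is disjoint from the corresponding path of $W'$, as otherwise $[v]$ would be connected to $\Omega$. At most three edges of
$W'$ leave $X_v$. So $X_v$ meets at most three vertical paths of $W'$. It therefore contains no whole horizontal path, and meets at most
three of those. The component of $v$ in $W'[X_v]$ is thus far from the outer cycle. In the interior of a hexagonal grid, at least four edges
leave any connected set with two or more degree-$3$ vertices. We conclude that $I_v$ consists of exactly three edges, one on each branch at
$v$, that all three leave $X_v$, and that $X_v$ meets $W'$ only in $v$ and in interior vertices of these branches.

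Suppose that $v$ and $v'$ are distinct deep vertices that are not joined by a branch. No edge of $I_{v'}$ has an end in $X_v$, so $X_v$ is
connected in $\Gm[S]-A-I_{v'}$. Since $v\notin X_{v'}$, the sets $X_v$ and $X_{v'}$ are disjoint.

We can choose $g>2|A|+2$ deep vertices, no two joined by a branch. At most $2|A|$ of their sets $X_v$ are incident with an edge of $A$. For
each of the others, the edges of $\Gm[S]$ leaving $X_v$ are precisely the three edges of $I_v$, and these lie in $\Gm[Y]$. Such a set $X_v$
contains every component of $\Gm[S]-Y$ that it meets. By~\eqref{two}, at most two of these sets contain a port. Hence some $X_v$ contains no
port and has $d_\Gm(X_v)=3$. This contradicts the assumption that $\Gm$ is $3$-cut-free.
\end{proof}

\section{Extensions}\label{sec:ext}

\paragraph{Capacities.}
Let $G$ be a simple graph with $n\ge3$ vertices and integer capacities $\mathrm{cap}(e)$. A set of paths has \emph{congestion} $\eta$ if each
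edge $e$ lies on at most $\eta\cdot\mathrm{cap}(e)$ of them. Paths may be listed with multiplicities.

\begin{theorem}\label{cap}
There is an integer $\gamma=(\log n)^{O(1)}$ with the following property. If demands $D(u,v)\ge0$ are fractionally routable in $G$, then in
randomized polynomial time we can find $\lfloor D(u,v)/\gamma\rfloor$ paths between every pair $u,v$, with congestion $2$. If no cut of $G$ has
capacity exactly $3$, we can find them with congestion $1$.
\end{theorem}

\begin{proof}
The first statement follows from the second by doubling the capacities. For the second, take $\gamma\ge8$, and route the demands
$\lfloor D/\gamma\rfloor$ fractionally with congestion $1/\gamma$, on at most $n^4$ paths. Fix the integer part of the flow on each path. The
remaining demands are integers of total value at most $n^4$.

Subtract the fixed flow from the capacities, and then truncate the capacities at $\gamma n^4$. The fixed flow uses at most
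$\lfloor\mathrm{cap}(e)/\gamma\rfloor$ units on $e$. So every edge whose capacity changed still has capacity at least $4$, and no cut has capacity
$3$. A cut either contains a truncated edge or retains half of its capacity, so the remaining demands have slack $\gamma/2$. Replacing
capacities by parallel edges gives a graph with at most $\gamma n^6$ edges. Theorem~\ref{main} applies if $\gamma$ is a large enough power of $\log n$.
\end{proof}

Together with the flow-cut theorem of~\cite{AR,LLR}, this shows that Theorem~\ref{main} holds with slack $(\log n)^{O(1)}$, however many parallel
edges there are. Doubling the edges shows that the same slack guarantees a half-integral multiflow in every graph.

\paragraph{Integral Concurrent Flow.}
\begin{corollary}\label{icf}
Integral Concurrent Flow has a randomized $(\log n)^{O(1)}$-approximation algorithm with congestion $2$. If no cut has capacity exactly $3$, it has
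one with congestion $1$.
\end{corollary}

\begin{proof}
Let $\lambda^*$ be the optimum. The demands $\lfloor\lambda^*D\rfloor$ are fractionally routable. So binary search finds $\lambda\ge\lambda^*/2$ for
which $\lfloor\lambda D\rfloor$ is fractionally routable. Theorem~\ref{cap} then gives
$\lfloor\lfloor\lambda D(u,v)\rfloor/\gamma\rfloor=\lfloor\lambda D(u,v)/\gamma\rfloor$ paths for each pair.
\end{proof}

\appendix
\section{Tight examples for Theorems~\ref{main} and~\ref{cap}}\label{tight}

There are instances on bounded-degree expanders that have slack $\Omega(\log n)$ and no fractional routing~\cite{AR,LLR}. Doubling the edges and the
demands makes the supply graph Eulerian. So the slack in Theorem~\ref{main} must be at least logarithmic.

We now show that the hypothesis on cuts cannot be dropped, and hence that congestion $2$ is optimal in Theorem~\ref{cap}. The example is a variant of the
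one in~\cite{GVY}. Let $L\ge2$ and $q=2L^2$. Take a $2qL\times2qL$ grid, and place terminals $s_1,\dots,s_q,t_1,\dots,t_q$ above it, in this order. Join
each terminal to the tops of its own $L$ consecutive columns. Then replace every nonterminal vertex of degree four by two adjacent vertices of degree three,
preserving planarity. The graph has $n=O(L^6)$ vertices. The demands are $s_it_i$ for $i=1,\dots,q$.

We can join every pair $s_i,t_i$ by $L$ paths, each going down a column, along a row of its own, and up another column. Together these paths use each edge at
most twice. So the demands have slack $L/2=\Omega(n^{1/6})$, and $L/2$ units can be routed fractionally between every pair.

Suppose that the demands could be routed on edge-disjoint paths. The ends of any two paths alternate on the outer face, so the two paths share a vertex. This
vertex is a terminal, because all other vertices have degree at most three. Each terminal lies on at most $L$ paths. Thus $\binom q2\le2q\binom L2$, that is,
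$q-1\le2L(L-1)$, which contradicts $q=2L^2$.

\end{document}
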